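# Shnirelman's inequality on compact manifolds and the diameter of the volume-preserving diffeomorphism group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact oriented Riemannian manifold of dimension at least three, and let $1\le p<\infty$. We prove that the $L^p$ geodesic distance on the group of volume-preserving diffeomorphisms of $M$ is comparable to the $L^p$ norm of the displacement in the universal cover. Hence the group has finite diameter if and only if $\pi_1M$ is finite. This proves the conjecture that Shnirelman's finite-diameter theorem extends from the cube to all simply connected manifolds. It also gives the sharp Shnirelman inequality on all of them.

## 1. Introduction

Throughout, $M$ is a compact connected oriented Riemannian manifold of dimension $n\ge3$, possibly with smooth boundary, and $\mu$ is its normalized volume. Unless stated otherwise, an *isotopy* is smooth, starts at the identity, preserves $\mu$, and has compact support in $\operatorname{int}M$. An isotopy with velocity field $u_t$ has $L^p$ length $\int_0^1\|u_t\|_p\,dt$.

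Let $G$ be the group of endpoints of isotopies. Let $d_p(f,g)$ be the infimum of the $L^p$ lengths of isotopies ending at $gf^{-1}$. For $p=2$ this is Arnold's distance, whose geodesics solve the Euler equations [AK].

### Previous results

On the cube $[0,1]^n$, $n\geq3$, Shnirelman proved that the $L^2$ diameter is finite [S1], and that $d_2(f,g)\le C\|f-g\|_2^{2/(n+4)}$ [S2]. Schiffer and Zizza [SZ] obtained the optimal exponent $1$ on the cube. They also proved an $L^p$ version for permutations of subcubes and $BV$ velocity fields.

Eliashberg and Ratiu [ER] stated without proof that the diameter is finite for every compact simply connected manifold of dimension at least three. This statement is called folklore in [BS] and is recorded as a conjecture in [Ma] and [BMS].

The diameter was known to be infinite under additional hypotheses on $\pi_1M$ [ER, BK], for instance when $\pi_1M$ modulo its centre is infinite [Ma, Proposition 3.2]. It is infinite for every compact orientable surface (see [Ma]), so the assumption $n\ge3$ is necessary.

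### New results

Let $\widetilde M$ be the universal cover, with distance $d$. Every isotopy lifts to $\widetilde M$. Let $\widehat G$ be the group of endpoints of these lifts. For $F\in\widehat G$, let $|F|_p$ be the infimum of the $L^p$ lengths of isotopies whose lift ends at $F$. Thus $d_p(\mathrm{id},f)$ is the infimum of $|F|_p$ over the $F\in\widehat G$ covering $f$.

If $T:\widetilde M\to\widetilde M$ commutes with deck transformations, its *displacement* $D_T(x)=d(\tilde x,T\tilde x)$ is a function on $M$.

**Theorem 1.** For $1\le p<\infty$ there is $C=C(M,p)$ such that
$$\|D_F\|_p\le |F|_p\le C\|D_F\|_p\qquad\text{for all }F\in\widehat G .$$

**Corollary 2.** Let $1\le p<\infty$.

1. $(G,d_p)$ has finite diameter if and only if $\pi_1M$ is finite.
2. An inequality $d_p(f,g)\le C\|d_M(f,g)\|_{L^p}$ holds on $G$ if and only if $M$ is simply connected.

The lower bound in Theorem 1 is Minkowski's inequality. The proof of the upper bound does not use the results for the cube quoted above.

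### Method

Jost, Kell and Rodrigues [JKR] represent a parametrized family of measures by transport maps from a fixed measure, chosen to depend regularly on the parameter. They then read the parameter as the variable of a random map. We use this idea twice.

In §3 the measures concentrate on a lattice of small balls. The transport maps are Knothe rearrangements, as in the Benedicks–Viana example discussed in [JKR]. Their regularity in the parameter lets us replace a diffeomorphism by a permutation at small cost. In §4 this yields a Hölder estimate on $M$, which allows us to reach a prescribed endpoint exactly.

In §5, one-dimensional optimal maps depending on position and time turn a random incompressible flow into a deterministic one. In §6 we construct an efficient random flow and finish the proof.

Several other ideas are borrowed. Discretization by permutations goes back to Lax [L] and Shnirelman [S1]. Generalized flows, and their description using an extra variable, are due to Brenier [B1, B2]. Speeding up particles in congested regions is the continuous counterpart of the pipes of variable width in [SZ].

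## 2. Preliminaries

### The completion

The norms $|\cdot|_q$, $1\le q<\infty$, are symmetric and subadditive, and $|HFH^{-1}|_q\le\operatorname{Lip}(H)|F|_q$. Together they make $\widehat G$ a metrizable topological group. Let $\overline G$ be its two-sided (Raikov) completion. The norms extend continuously to $\overline G$ and define its topology.

Let $\Gamma$ be the Polish group of measure-preserving automorphisms of $\widetilde M$ commuting with deck transformations, with local convergence in measure. The inclusion $\widehat G\to\Gamma$ extends to a continuous homomorphism $h\mapsto T_h$ on $\overline G$. Write $D_h=D_{T_h}$. Fatou's lemma gives $\|D_h\|_q\le|h|_q$.

For open $U\subset\operatorname{int}M$, let $\widehat G(U)$ be the subgroup given by isotopies compactly supported in $U$, and let $\overline G(U)$ be its closure in $\overline G$.

If $f_t,f'_t$ have velocities $u_t,u'_t$, then $f_t^{-1}f'_t$ has velocity $(f_t^{-1})_*(u_t'-u_t)$. Hence their lifted endpoints satisfy
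$$|F^{-1}F'|_q\le \sup_t\operatorname{Lip}(f_t^{-1})\int_0^1\|u'_t-u_t\|_q\,dt. \tag{1}$$

### Charts

A *cube* $B\subset\operatorname{int}M$ is the image of $(0,1)^n$ under a smooth embedding $[0,1]^n\to M$ with constant Jacobian. Every point of $M$ has a neighbourhood that is the closure of a cube: in a chart, replace the last coordinate by the integral of the volume density.

Fix cubes $B_1,\dots,B_J$ and closed coordinate boxes $K_i'\subset K_i\subset\overline B_i$. We require that the $K_i'$ cover $M$, and that each set in this chain lies in the interior of the next, relative to $M$. In particular $K_i\cap\operatorname{int}M\subset B_i$.

**Lemma 3.** For some $k\ge0$, the domain
$$\Omega=\Big(\big((0,2k+1)\times(0,3)\big)\setminus\bigcup_{l=1}^k[2l-1,2l]\times[1,2]\Big)\times(0,1)^{n-2}$$
embeds in $\operatorname{int}M$ with constant Jacobian, so that its complement $S$ is a finite union of submanifolds of codimension at least two. Moreover, $\widehat G(\Omega)$ is dense in $\widehat G$.

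*Proof.* Take a self-indexing Morse function $\varphi$, with $\partial M$ a regular top level. Let $\Omega'$ be the set of interior points whose descending gradient trajectories enter $\{\varphi<3/2\}$. Its complement consists of the ascending manifolds of critical points of index at least two.

The flow identifies $\Omega'$ with the interior of a connected orientable 1-handlebody, so $\Omega'$ is diffeomorphic to some $\Omega$. By Greene–Shiohama [GS], two positive volume forms of the same finite total volume on a connected open oriented manifold are related by a diffeomorphism. This gives the constant Jacobian.

For density, by (1) and a partition of unity in time, it suffices to approximate a smooth divergence-free field $u$, tangent to $\partial M$, by divergence-free fields in $C_c^\infty(\Omega)$. We do this in $L^q$, $1<q<\infty$, by Hahn–Banach.

Suppose a 1-form $\xi\in L^{q'}$ annihilates all the latter fields. By de Rham's theorem, $\xi=d\psi$ on $\Omega$. In any chart almost every coordinate line misses $S$, so the bounded truncations $\psi_N$ belong to $W^{1,q'}(\operatorname{int}M)$. Thus $\int d\psi_N(u)\,d\mu=0$. Letting $N\to\infty$ gives $\int\xi(u)\,d\mu=0$. ∎

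We identify $\Omega$ with its image. By general position, $B\cap\Omega$ is connected for every cube $B$, and $\pi_1\Omega\to\pi_1M$ is onto. We also have:

**(K)** The kernel of $\pi_1\Omega\to\pi_1M$ is normally generated by finitely many free loops, each lying in $B\cap\Omega$ for some cube $B$.

To see this, subdivide a null-homotopy into small triangles and push its 1-skeleton off $S$. Finitely many loops suffice because $\pi_1\Omega$ is finitely generated and $\pi_1M$ is finitely presented.

## 3. From diffeomorphisms to permutations

Let $r$ be a negative power of $2$. *Cells* are the closed cubes of the lattice $r\mathbb Z^n$. A *lattice domain* $U$ is a connected interior of a finite union of cells, this union being smoothly embedded in $M$ with constant Jacobian. We only use cubes and domains with $\overline U\subset\Omega$.

The *core* of a cell is the closed ball of radius $\eta r$ about its centre. The constant $\eta=\eta(n)\le1/100$ is fixed in Lemma 5.

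Let $\mathcal P_r(U)$ be the group, under pointwise composition, of isotopies compactly supported in $U$ whose endpoint is, near each core, a translation taking that core onto a core. We use one letter $g$ for the isotopy, its endpoint, and its lift in $\widehat G$.

The *tracks* of $g$ are the paths of the centres. Let $[g]\in\Gamma$ translate each whole cell as $g$ translates its core, with the lift given by the track. Outside $U$, let $[g]$ be the identity.

We move cores using the following cutoff. Suppose a divergence-free field on a ball of radius $4\eta r$ satisfies
$$|u|\le Cr,\qquad|\nabla u|\le C. \tag{2}$$
Cutting off the Poincaré primitive of $\iota_u\,dx$ gives a divergence-free field compactly supported in that ball. It agrees with $u$ on the concentric ball of radius $3\eta r$ and satisfies (2) with a larger constant.

In particular, fields satisfying (2) generate *swaps*, which exchange the cores of two adjacent cells inside their union. They also generate *twists*, which rotate a core through $2\pi$ inside its cell.

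**Proposition 4.** There is a homomorphism $R:\mathcal P_r(U)\to\overline G(U)$, compatible with enlarging $U$, such that $T_{R(g)}=[g]$ and the following hold.

(i) For $q<\infty$,
$$|R(g)g^{-1}|_q\le C_{n,q}\,\Lambda\, r\operatorname{Lip}(g)\,\mu(\operatorname{supp}g)^{1/q}.$$
Here $\operatorname{Lip}(g)$ is Euclidean, and $\Lambda$ bounds the differential of the embedding into $M$ on the cells meeting $\operatorname{supp}g$.

(ii) If all tracks of $g$ are loops contractible in $U$, then $R(g)=R(\tau)$ for a product $\tau$ of twists in distinct cells.

*Proof.* We compute with $r=1$. Rescaling gives the factor $r$ in (i).

**The transport maps.** Let $b$ be 1-periodic with integral $1$ over a period. On $[0,1]$, let it be a multiple of $\exp\big(-1/(\eta^2/n-(t-\frac12)^2)\big)$ for $|t-\frac12|<\eta/\sqrt n$, and zero elsewhere. Then $|b'|\le C_\varepsilon b^{1-\varepsilon}$ for all $\varepsilon\in(0,1)$.

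For $0<\lambda\le1$, put $m_0=1$ and
$$m_j=\lambda+(1-\lambda)b(x_1)\cdots b(x_j),\qquad
H_\lambda(x)_j=x_j+\Big(1-\frac{\lambda}{m_{j-1}}\Big)\int_0^{x_j}(b-1).$$
The map $H=H_\lambda$ is triangular, with $\partial_jH_j=m_j/m_{j-1}>0$. It is a diffeomorphism with Jacobian $m_n$. It preserves each cell, commutes with lattice translations, and is the identity for $\lambda=1$.

We have $\lambda\le m_j\le Cm_{j-1}$, and
$$|\nabla(\lambda/m_j)|\le C\lambda m_j^{-1-\varepsilon}\le C\lambda^{-\varepsilon},
\qquad |\partial_\lambda(\lambda/m_j)|\le C/m_j .$$
Hence $|DH|\le C\lambda^{-\varepsilon}$ and $|\partial_\lambda H_j|\le C/m_{j-1}$. The field $w=DH^{-1}\partial_\lambda H$ solves
$$\frac{m_j}{m_{j-1}}\,w_j=\partial_\lambda H_j-\sum_{i<j}(\partial_iH_j)\,w_i .$$
Induction gives $|w_j|\le C\lambda^{-(j-1)\varepsilon}/m_j$. Therefore
$$|DH|\le C\lambda^{-\varepsilon},\qquad |w|\le C\lambda^{-(n-1)\varepsilon}/m_n. \tag{3}$$

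**Definition of $R$ and proof of (i).** The density $m_n$ is periodic and equals $\lambda$ off the cores. So $m_n\circ g=m_n$, and $g_\lambda=H_\lambda gH_\lambda^{-1}$ preserves volume. Lifting $H_\lambda$ so that it preserves lifted cells, we obtain a smooth path $g_\lambda$ in $\widehat G(U)$, equal to $g$ at $\lambda=1$. Its velocity is
$$(\partial_\lambda g_\lambda)(Hx)=DH(gx)\big[w(gx)-Dg(x)w(x)\big].$$
This vanishes for $x\notin\operatorname{supp}g$. Changing variables and using (3),
$$\|\partial_\lambda g_\lambda\|_q\le C\Lambda\operatorname{Lip}(g)\lambda^{-n\varepsilon}\Big(\int_{\operatorname{supp}g}m_n^{1-q}d\mu\Big)^{1/q}
\le C\Lambda\operatorname{Lip}(g)\,\lambda^{1/q-1-n\varepsilon}\mu(\operatorname{supp}g)^{1/q}.$$
For $\varepsilon<1/(nq)$ this is integrable on $(0,1)$. The same holds for $g^{-1}$. Thus $R(g)=\lim_{\lambda\to0}g_\lambda$ exists in $\overline G(U)$, defines a homomorphism, and satisfies (i).

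The image of a core under $H_\lambda$ fills a fraction at least $1-\lambda$ of its cell, and there $g_\lambda=[g]$. Hence $T_{R(g)}=[g]$.

**Proof of (ii).** Let $K$ be the union of the $N$ cores, slightly enlarged. The space $\operatorname{Emb}(K,U)$ is weakly equivalent to $\operatorname{Conf}_N(U)\times GL_n(\mathbb R)^N$. Since the diagonals have codimension $n\ge3$, we have $\pi_1\operatorname{Conf}_N(U)=(\pi_1U)^N$. A twist generates $\pi_1GL_n^+=\mathbb Z/2$. After composing with twists, we may therefore assume that the isotopy restricts to a contractible loop in $\operatorname{Emb}(K,U)$. We must show $R(g)=1$.

The restriction map $\operatorname{Diff}_c(U)\to\operatorname{Emb}(K,U)$ is a fibration [P]. So there is a path $k_t$ from the identity to $g$ through diffeomorphisms compactly supported in the connected set $W=U\setminus\text{cores}$.

The forms $k_t^*\mu-\mu$ have compact support in $W$ and integral zero, and vanish for $t=0,1$. Apply Moser's argument [Mo], with compactly supported primitives chosen linearly. It makes $k_t$ volume-preserving without changing its endpoints. Its lifted endpoint is the given lift $g$, since both fix the lifted centres.

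Let $u_t$ be its velocity. As $m_n=\lambda$ on $W$, the isotopy $H_\lambda k_tH_\lambda^{-1}$ preserves volume. By (3),
$$|g_\lambda|_q\le C\lambda^{1/q-\varepsilon}\int_0^1\|u_t\|_q\,dt\longrightarrow0 .\qquad∎$$

Call $g\in\mathcal P_r(U)$ a *step* if it is generated by a field satisfying (2) with a dimensional constant. If that field is supported in a set of measure $\varepsilon$, then (i) gives
$$|R(g)|_q\le C_{n,q}\Lambda\, r\,\varepsilon^{1/q}. \tag{4}$$
A *round* of disjoint swaps is a step, and so is a product of twists in distinct cells.

**Lemma 5.** For $\eta(n)$ sufficiently small, the following holds. For any fixed lattice domain $U$ and $F\in\widehat G(U)$, there are $g_r\in\mathcal P_r(U)$ with $R(g_r)\to F$ as $r\to0$.

*Proof.* Subdivide the isotopy and use continuity of multiplication. We may then assume that $F$ covers a map $f$ with $\|Df-I\|\le1/10$.

By Hall's theorem, as in [L], there is a permutation $\sigma$ of the cells such that $f(Q)\cap\sigma(Q)$ has positive measure for every $Q$. For centres $c$ we get $|f(c)-\sigma(c)|\le C_nr$. Consider the paths
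$$\gamma_c(t)=(1-t)f(c)+t\sigma(c)+t(1-t)r\xi_c,\qquad|\xi_c|\le1 .$$
For cells disjoint from $\operatorname{supp}f$, take $\xi_c=0$. These paths are constant. We choose the other $\xi_c$ successively so that all paths stay $10\eta r$ apart.

There is $t_0(n)>0$ such that separation by $r/4$ is automatic outside $[t_0,1-t_0]$. Only $C_n$ other paths can come within $r$ of $\gamma_c$. Each excludes those $\xi_c$ within $C_n\eta$ of a curve of length at most $C_n$, a set of volume at most $C_n\eta^{n-1}$. A choice therefore exists if $\eta(n)$ is small.

Now deform $f$ on each ball $B(c,2\eta r)$ in three stages.

1. Use $f(c)+s^{-1}\big(f(c+s(x-c))-f(c)\big)$, with $s$ decreasing from $1$ to $0$.
2. Deform the linear part to $I$ through the powers $Df(c)^s$.
3. Translate along $\gamma_c$.

These deformations preserve volume, and their fields satisfy (2) with a constant depending on $f$. Cut them off in disjoint balls. For small $r$ this gives an isotopy $k_r$, compactly supported in $U$, with $|k_r|_q=O(r)$, $\operatorname{Lip}(k_r)=O(1)$, and $g_r=k_rF\in\mathcal P_r(U)$. Proposition 4(i) finishes the proof. ∎

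**Lemma 6.** For a cube $B$, $q<\infty$, and $\alpha=1/(4\max(n,q))$,
$$|h|_q\le C_{B,q}\|D_h\|_1^{\alpha}\qquad\text{for all }h\in\overline G(B).$$
In particular, if $h\in\overline G(B)$ and $T_h=1$, then $h=1$.

*Proof.* Any permutation of an $m\times\dots\times m$ grid is a product of at most $(2n-1)m$ rounds [ACG]. If $g,g'\in\mathcal P_r(B)$ induce the same permutation, Proposition 4(ii) and (4) give $|R(g'^{-1}g)|_q\le Cr$. By Lemma 5, it suffices to realize a permutation $\sigma$ with $\|D_\sigma\|_1\le\theta$ by rounds whose costs (4) sum to at most $C\theta^\alpha+o(1)$ as $r\to0$. This is immediate for $\theta\ge1$.

For $\theta<1$, divide $B$ into dyadic blocks of side comparable to $\theta^{1/2}$. A point leaving its block is either within $\theta^{3/4}$ of its boundary or displaced by at least $\theta^{3/4}$. So the union $A$ of cells leaving their blocks has measure $\varepsilon\le C\theta^{1/4}$.

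Choose a block-preserving permutation $\sigma_0$ equal to $\sigma$ off $A$. Routing in all blocks simultaneously realizes it at cost $C\theta^{1/2}$.

The permutation $\sigma_0^{-1}\sigma$ is supported in $A$. Mark the cores of $A$ and route them into a subcube of side at most $C\varepsilon^{1/n}+r$, omitting all swaps of two unmarked cores. This costs $C\varepsilon^{1/q}$. Perform the required permutation in the subcube, at cost $C(\varepsilon^{1/n}+r)$. Finally, reverse the first routing. ∎

## 4. A Hölder estimate on $M$

Fix $p$, and let $\alpha$ be the exponent of Lemma 6 for $q=p$. From now on, constants $C$ depend only on $M$ and $p$.

For dyadic $s\le1/8$, let $\Omega_s$ be the set of points of $\Omega$ at $\ell^\infty$ distance more than $s$ from its Euclidean boundary. It is a lattice domain for all $r\le s$, and its inclusion in $\Omega$ is a homotopy equivalence.

Let $W_r\subset\Gamma$ be the group of maps that permute the cells of $\Omega_r$ by translations, with an arbitrary continuous lift on each cell, and are the identity elsewhere.

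**Lemma 7.** For small $r$, the map $g\mapsto[g]$ from $\mathcal P_r(\Omega_r)$ to $W_r$ is onto, and $R(g)=j_r([g])$ for a homomorphism $j_r:W_r\to\overline G$.

*Proof.* A single core can be pushed along any homotopy class of loops, avoiding the other cores. These pushes and the swaps give all of $W_r$.

Lemma 6, applied to a cell, shows that $R$ kills twists. By Proposition 4(ii), $R(g)$ therefore depends only on the homotopy classes of the tracks in $\Omega$.

Suppose $[g]=1$. Every track is then a loop contractible in $M$. By (K), $R(g)$ is a product of conjugates of elements $R(k)^{\pm1}$, where $k$ pushes one core around one of finitely many fixed loops, each in some $B\cap\Omega$. For small $r$ this push can be performed in a lattice domain contained in $B$. Then $R(k)\in\overline G(B)$ and $[k]=1$, so $R(k)=1$ by Lemma 6. ∎

**Proposition 8.** There are $q\in(p,\infty)$ and $\beta,c>0$ such that, for $F\in\widehat G$,
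$$|F|_p\le C\|D_F\|_q^\beta\qquad\text{whenever }\|D_F\|_q<c. \tag{5}$$

*Proof.* Choose a dyadic cube
$$\Pi\subset(\tfrac14,\tfrac34)\times(\tfrac54,\tfrac74)\times(\tfrac14,\tfrac34)^{n-2}\subset\Omega$$
contained in some $K_i$. Renumber so that $\Pi\subset K_1$ and the interior of each $K_i$, $i\ge2$, meets that of some $K_{i'}$ with $i'<i$. Fix $s_0\le 1/8$ and $\varepsilon_0>0$ so that $\Pi$ and all the sets $K_i\cap K_{i'}\cap\Omega_{s_0}$ have measure greater than $3\varepsilon_0$.

By Lemma 3 we may assume $F\in\widehat G(\Omega_s)$ for some $s\le s_0$. Call the cells of $\Omega_s$ *admissible*. Below, $r$ is sufficiently small depending on $s$, but no constant $C$ depends on $s$ or $r$. Write $\nu(\sigma)=|j_r\sigma|_p$.

**Local permutations.** Call $\sigma\in W_r$ *local* if it permutes admissible cells in one $K_i$, lifted along paths in $B_i$. We claim
$$\nu(\sigma)\le C\|D_\sigma\|_1^\alpha\le C\mu(\operatorname{supp}\sigma)^\alpha. \tag{6}$$
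Indeed, $K_i\cap\overline\Omega_s$ is compact in the connected open set $B_i\cap\Omega$. For small $r$ it lies in a lattice domain inside $B_i\cap\Omega_r$, and $\sigma$ is a product of swaps there. So $j_r\sigma\in\overline G(B_i)$, and Lemma 6 applies.

**Loops.** For $1\le l\le k$ and each cell centre $(t,t',y)\in\Pi$, consider the lattice cycle
$$\partial\big([t,2l+1-t]\times[t,3-t]\big)\times\{y\}.$$
For fixed $l$, the distinct cycles are disjoint and lie in $\Omega_{1/8}$. Each has $O(1/r)$ cells and crosses $\Pi$ in a row of $\ell\asymp1/r$ cells. They represent one class $a_l\in\pi_1M$, based in $B_1$. The classes $a_1,\dots,a_k$ generate $\pi_1M$.

For a union $A$ of admissible cells in $K_1$, let $\mathsf L(a,A)\in W_r$ send each cell of $A$ around $a$ and back to itself, fixing all other cells. We claim
$$\nu\big(\mathsf L(a_l^{\pm1},A)\big)\le C\mu(A)^\alpha\qquad\text{if }\mu(A)\le\varepsilon_0. \tag{7}$$

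Suppose $A$ has $m$ cells, and mark their cores. Conjugating by a local permutation costs at most $C\mu(A)^\alpha$. So we may assume the marked cores lie in $\Pi$ on $\lceil m/\ell\rceil$ cycles, forming a consecutive block on each.

On each cycle, move the marked block forward past all the other cores by swaps. This takes $O(1/r)$ rounds with at most $m$ swaps each, and costs $C(mr^n)^{1/p}$ by (4). Then shift all cores of each cycle forward by the length of its marked block. A simultaneous shift by one cell is a step, so the shifts cost at most
$$C\min(m,\ell)\,r\,\big(\lceil m/\ell\rceil r^{n-1}\big)^{1/p}\le C(mr^n)^{1/p}.$$
The marked cores have made one full turn, and the other tracks are contractible loops. Since $\alpha\le1/p$, this proves (7).

**Decomposition.** Fix $q>\max(p,2/\alpha)$, and let $\|D_F\|_q<\theta<c$, with $c$ small. By Lemma 5, $F$ is a limit of elements $j_r\sigma$ involving only admissible cells. For small $r$ we have $\|D_\sigma\|_q\le\theta$, and lifted admissible cells have diameter at most $\theta$.

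Partition $M$ into the sets $P_i=K_i'\setminus\bigcup_{l<i}K'_l$. Assign each admissible cell to the $P_i$ containing its centre. For small $r$, that cell lies in $K_i$. Call it *good* if its centre has displacement at most $\sqrt\theta$ and lies at distance more than $\sqrt\theta$ from all $\partial K_l'$. The union $A$ of the remaining admissible cells has measure $\varepsilon\le C\sqrt\theta\le\varepsilon_0$.

On the good cells assigned to $P_i$, the map $\sigma$ agrees with a local permutation $\sigma_i$ of all cells assigned to $P_i$. We have $\|D_{\sigma_i}\|_1\le C\sqrt\theta$. The element $\sigma'=(\sigma_1\cdots\sigma_J)^{-1}\sigma$ is the identity off $A$.

Mark the cells of $A$. For $i=J,\dots,2$, exchange the marked cells currently in $K_i$ with unmarked admissible cells in $K_i\cap K_{i'}$. The resulting product $\kappa$ of local permutations takes $A$ into $K_1$, and $\nu(\kappa)\le C\varepsilon^\alpha$. Hence
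$$\kappa\sigma'\kappa^{-1}=\tau\prod_{Q\subset\kappa(A)}\mathsf L(a_Q,Q),$$
where $\tau$ is local and supported in $\kappa(A)$.

Local permutations have uniformly bounded displacement, so the last product has displacement bounded by $C$ in $L^q$. By the Švarc–Milnor lemma and Chebyshev's inequality, the cells for which $a_Q$ has word length at least $m$ have total measure at most
$$\min(\varepsilon,Cm^{-q})\le C\varepsilon^{1/2}m^{-q/2}.$$
Write each $a_Q$ as a shortest word. For each $m$ in turn, apply all the $m$-th letters, using (7) at most $2k$ times. The total cost is at most $C\varepsilon^{\alpha/2}\sum_m m^{-q\alpha/2}\le C\varepsilon^{\alpha/2}$.

Together with (6), this gives $\nu(\sigma)\le C\theta^{\alpha/4}$. Let $r\to0$ and then $\theta\downarrow\|D_F\|_q$. ∎

### Extension to measurable maps and random points

Keep this $q$. Let $\Gamma_b\subset\Gamma$ be the subgroup of maps with bounded displacement. Then $\widehat G$ is dense in $\Gamma_b$ for the distance $\|d(T,T')\|_q$.

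Indeed, elements of $W_r$ are limits of elements of $\widehat G$ by Lemma 7. Given $T\in\Gamma_b$, the weak approximation theorem [H] approximates its projection in measure by permutations of cells of $\Omega_s$, with $r\ll s\ll1$. By Lusin's theorem, $T$ is nearly constant on most of a lifted cell, apart from cells of small total measure. On the typical cells choose the lift nearest to that constant. On the others choose lifts of uniformly bounded displacement. These maps converge to $T$ boundedly in measure.

By (5), $|\cdot|_p$ is uniformly continuous for this distance, so it extends to $\Gamma_b$, where (5) still holds. The extension is subadditive, because
$$\|d(FF',TT')\|_q\le\operatorname{Lip}(F)\|d(F',T')\|_q+\|d(F,T)\|_q .$$

Call a random point of $\widetilde M$ *uniform* if its projection has law $\mu$. A *pair* consists of uniform points $X,Y$ with $d(X,Y)$ bounded. Its *law* is taken in $(\widetilde M\times\widetilde M)/\pi_1M$. Pairs *converge* if their laws converge weakly and the distances $d(X,Y)$ are uniformly bounded.

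**Lemma 9.** There is a function $\delta(X,Y)$ of the law of a pair which is continuous under convergence, satisfies the triangle inequality, and has $\delta(X,TX)=|T|_p$ for $T\in\Gamma_b$. Every pair is a limit of pairs $(X,T_iX)$ with $T_i\in\Gamma_b$.

*Proof.* Work on a standard nonatomic probability space. Call a uniform $X$ *invertible* if its projection is a measure isomorphism onto $M$. Every uniform point is an $L^\infty$ limit of invertible ones: partition $M$ finely and choose an isomorphism over each piece.

For an invertible pair there is a unique $T\in\Gamma_b$ with $Y=TX$. Set $\delta(X,Y)=|T|_p$. This satisfies the triangle inequality, so by (5) it extends to all pairs, continuously in $L^q$. The last assertion of the lemma follows. If invertible $X_i$ converge uniformly to $X$, then $TX_i\to TX$ boundedly in probability, by Lusin's theorem. Hence $\delta(X,TX)=|T|_p$ for every uniform $X$.

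By Skorokhod's theorem, convergent pairs can be realized so as to converge in $L^q$, after choosing nearest lifts. So $|T_i|_p$ converges whenever the pairs $(X,T_iX)$ converge. Interlacing two such sequences shows that the limit depends only on the limiting law. Thus $\delta$ depends only on the law, and another application of Skorokhod's theorem gives continuity. ∎

## 5. Realizing generalized flows

A *generalized flow* is a random path $(Z_t)_{0\le t\le1}$ in $\widetilde M$ such that each $Z_t$ is uniform and the speed is bounded by some constant $L$. Put
$$\mathcal A(Z)=\Big(\mathbb E\int_0^1|\dot Z_t|^p\,dt\Big)^{1/p}.$$

**Proposition 10.** $\delta(Z_0,Z_1)\le C\mathcal A(Z)$, with $C$ independent of $L$.

*Proof.* **Step 1: flows with an extra variable.** Let $\mathbb T=\mathbb R/\mathbb Z$. Consider a smooth volume-preserving flow $\Phi_t$ on $M\times\mathbb T$ with velocity $(v_t,w_t)$, where $v_t$ vanishes near the boundary. Start a trajectory with law $\mu\otimes dz$ and lift its $M$-component. Let $N(\Phi)$ be the value of $\delta$ on the endpoints. By Lemma 9, $N$ is subadditive under concatenation and continuous under uniform convergence of lifted endpoints. We claim
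$$N(\Phi)\le C\int_0^1\|v_t\|_{L^p(M\times\mathbb T)}\,dt. \tag{8}$$

Fix a time. The mean $\bar v=\int v\,dz$ is divergence-free, and $v-\bar v=\partial_z\Psi$ with $\Psi=\int_0^z(v-\bar v)$. Apply a fixed partition of unity supported in the boxes $K_l$ to $\Psi$, and take cube coordinates. This writes $(v,w)$ as the sum of three kinds of divergence-free fields:

- the field $(\bar v,0)$;
- a field with zero $M$-component;
- at most $nJ$ fields $(\partial_z\psi\,e_i,-\partial_i\psi)$, with $\psi\in C_c^\infty(B_l\times\mathbb T)$.

Each $M$-component has $L^p$ norm at most $C\|v\|_p$. By the Lie–Trotter formula, it suffices to show $N(\exp tV')\le t\|v'\|_p$ for each such autonomous field $V'=(v',w')$. This is immediate for the first two kinds.

For the third, choose $j\ne i$. On $B_l$ consider the divergence-free field
$$u^\varepsilon(x)=\big[(\partial_z\psi+\varepsilon\partial_j\psi)e_i-\varepsilon\,\partial_i\psi\,e_j\big](x,x_j/\varepsilon).$$
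Along its trajectories, $(x,x_j/\varepsilon)$ solves the equation of $V'$ up to an error $O(\varepsilon)$. Also, $(x,x_j/\varepsilon)$ equidistributes in $B_l\times\mathbb T$ as $\varepsilon\to0$. By Gronwall's inequality and Lemma 9,
$$N(\exp tV')=\lim_{\varepsilon\to0}|\exp tu^\varepsilon|_p\le t\lim_{\varepsilon\to0}\|u^\varepsilon\|_p=t\|v'\|_p .$$
This proves (8).

**Step 2: smoothing.** Fix a small $\varepsilon>0$. Choose a finite $\varepsilon$-net $\gamma_1,\gamma_2,\dots$ in the space of $L$-Lipschitz paths in $M$. Label $Z$ by the first index $a\geq1$ for which its projection is within $\varepsilon$ of $\gamma_a$. We make three modifications, using independent randomness. Each keeps all time marginals uniform.

First, if $\partial M\ne\emptyset$, solve a Neumann problem to obtain a field of divergence $-1$ pointing strictly inward. Let $\chi$ be its time-$\varepsilon$ map. With probability $e^{-\varepsilon}$, replace the path by its image under $\chi$. Otherwise replace it by a constant path uniformly distributed in $M\setminus\chi(M)$, with label $0$. If $M$ is closed, put $\chi=\mathrm{id}$ and do nothing.

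Second, extend the path constantly outside $[0,1]$, and shift time by a random amount with a smooth density supported in $(-\varepsilon,\varepsilon)$.

Third, choose finitely many divergence-free fields $V_i$, compactly supported in $\operatorname{int}M$, that span the tangent space at every point of $\chi(M)$. Apply the random volume-preserving diffeomorphism $h_\xi=\exp\sum\xi_iV_i$. Here $\xi$ has a smooth density with support so small that $h_\xi$ is $\varepsilon$-close to the identity in $C^1$, and $\xi\mapsto h_\xi(x)$ is a submersion there for every $x\in\chi(M)$.

The modified flow $Z'$ has speed at most $2L$, and $\mathcal A(Z')\le2\mathcal A(Z)$. Let $\rho_a(t,x)$ and $m_a(t,x)$ be the mass and momentum densities on $M$ of the paths with label $a$. For $a\geq1$ they are smooth, by the submersion property and the convolution in time. Also $\rho_0=1-\sum_{a\ge1}\rho_a$ and $m_0=0$. We have
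$$\partial_t\rho_a+\operatorname{div}m_a=0,\qquad|m_a|\le2L\rho_a .$$
For $a\ge1$, $\rho_a(t,\cdot)$ vanishes near $\partial M$ and is supported within $C_L\varepsilon$ of $\gamma_a(t)$.

**Step 3: representing the kernel by maps.** Take smooth probability densities $b_a$ on $\mathbb T$ with disjoint supports. Set
$$\rho=\varepsilon^2+(1-\varepsilon^2)\sum_a\rho_ab_a,\qquad m=(1-\varepsilon^2)\sum_am_ab_a .$$
The flow $\Xi_t$ of $(m/\rho,0)$ on $M\times\mathbb T$ transports $\rho(0)$ to $\rho(t)$.

Each $\rho(t,x,\cdot)$ is a positive probability density. The monotone transports of these densities to Lebesgue measure combine into diffeomorphisms
$$\Theta_t(x,z)=\Big(x,\int_0^z\rho(t,x,z')\,dz'\Big).$$
Thus $\Phi_t=\Theta_t\Xi_t\Theta_0^{-1}$ preserves volume.

Let $(Y_t,z)$ be a trajectory of $\Xi$ with initial law $\rho(0)$, and let $\widetilde Y$ lift $Y$. By (8) and Jensen's inequality,
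$$\delta(\widetilde Y_0,\widetilde Y_1)=N(\Phi)\le C\Big(\int_0^1\!\!\int_{M\times\mathbb T}|m|^p\rho^{1-p}\Big)^{1/p}\le C\mathcal A(Z')\le 2C\mathcal A(Z).$$

At a fixed time, the event that $b_a(z)>0$ and $Y_t\notin\operatorname{supp}\rho_a(t)$ for some $a\geq1$ has probability at most $\varepsilon^2$. Apply this at $O(1/\varepsilon)$ equally spaced times, and use $|\dot Y|\le2L$. Outside an event of probability $O(\varepsilon)$, the whole path $Y$ stays within $C_L\varepsilon$ of the $\gamma_a$ selected by $z$. The distribution of this index is within $O(\varepsilon)$ in total variation of that of the original label.

So $Y$ converges in law to the projection of $Z$, in the uniform topology, as $\varepsilon\to0$. The lifted endpoint pairs converge too, and Lemma 9 concludes the proof. ∎

## 6. An efficient generalized flow

Fix $T\in\Gamma_b$ and write $D=D_T$. We also write $T$ for the induced map of $M$.

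**Lemma 11.** There is a measurable family of paths $\gamma_{x,\omega}$ in $M$, $\omega\in[0,1]$, of length at most $CD(x)$, whose lifts join $\tilde x$ to $T\tilde x$, with the following property. The formula
$$\int_M\varphi\,I\,d\mu=\int_M\int_0^1\Big(\int_{\gamma_{x,\omega}}\varphi\,d\ell\Big)d\omega\,d\mu(x)$$
defines a bounded function $I\geq0$, and $\|I\|_p\le C\|D\|_p$.

*Proof.* We use the standard pencil of broken segments. Fix $r_0>0$ such that every closed ball of radius $3r_0$ in $M$ lies in some $\overline B_i$. Given $x,y$ at distance $t\le3r_0$, work in such a cube. Choose $w$ uniformly in $[0,1]^n\cap B(x,|x-y|)$, and follow $[x,w]\cup[w,y]$. For $\varphi\ge0$, polar coordinates about the endpoints give
$$\mathbb E\int_\gamma\varphi\,d\ell\le C\big(\mathcal I_{Ct}\varphi(x)+\mathcal I_{Ct}\varphi(y)\big),\qquad
\mathcal I_t\varphi(x)=\int_{B(x,t)}\frac{\varphi(z)\,d\mu(z)}{d_M(x,z)^{n-1}} .$$
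We have $\|\mathcal I_t\varphi\|_1\le C\|\varphi\|_1$ and $\mathcal I_t\varphi\le Ct\,\mathcal M\varphi$, where $\mathcal M$ is the Hardy–Littlewood maximal operator.

If $D(x)\le r_0$, use this path from $x$ to $Tx$. Otherwise divide a shortest path from $\tilde x$ to $T\tilde x$ into $\lceil D(x)/r_0\rceil$ equal pieces. Replace each interior division point by a uniform random point in its $r_0$-ball, and join consecutive points as above. The new interior points have uniformly bounded densities. In both cases,
$$\mathbb E\int_{\gamma_{x,\omega}}\varphi\,d\ell\le C\big(\mathcal I_{CD(x)}\varphi(x)+\mathcal I_{CD(x)}\varphi(Tx)+D(x)\|\varphi\|_1\big).$$
The integral over $x$ is at most $C(1+\|D\|_1)\|\varphi\|_1$, so $I$ exists and is bounded. By the maximal theorem on $L^{p'}$, $1<p'\le\infty$, the integral is also at most $C\|D\|_p\|\varphi\|_{p'}$. Duality gives the result. ∎

**Lemma 12.** There is a generalized flow with
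$$\mathcal A(Z)\le C\|D\|_p,\qquad \|d(Z_1,TZ_0)\|_s\le\tfrac14\|D\|_s\quad\text{for }s=p,q .$$

*Proof.* Fix $\varepsilon\in(0,1/4)$. Traverse $\gamma=\gamma_{x,\omega}$ with speed $(|\gamma|+I(z))/\varepsilon$ at the point $z$, where $|\gamma|$ is its length. The speeds are bounded, and the travel time $\tau(x,\omega)$ is at most $\varepsilon$. Constant paths take zero time.

Averaged over $(x,\omega)$, the time spent travelling has a density $\theta$ on $M$. Since the speed is at least $I/\varepsilon$, the definition of $I$ gives $0\le\theta\le\varepsilon$. Also $\int\theta\,d\mu=\iint\tau\,d\omega\,d\mu$.

Consider the suspension flow over $(x,\omega)\mapsto(Tx,\omega)$ with roof
$$1-\theta(x)+\tau(x,\omega)\in[1-\varepsilon,1+\varepsilon].$$
With $u$ denoting the height, it preserves the probability measure $d\mu\,d\omega\,du$. Associate to it a particle that waits at $x$ for time $1-\theta(x)$ and then travels along $\gamma_{x,\omega}$ to $Tx$. At every time its position has law
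$$(1-\theta)\mu+\theta\mu=\mu .$$
Its lifted trajectory is therefore a generalized flow $Z$. By stationarity,
$$\mathcal A(Z)^p=\varepsilon^{1-p}\iint\!\!\int_\gamma(|\gamma|+I)^{p-1}d\ell\,d\omega\,d\mu
\le C\varepsilon^{1-p}\big(\|D\|_p^p+\|I\|_p^p\big)\le C\varepsilon^{1-p}\|D\|_p^p .$$

If the initial height lies in $[\varepsilon,1-2\varepsilon]$, the particle waits at $x$ at time $0$, makes one journey, and waits at $Tx$ at time $1$. In that case $Z_1=TZ_0$.

For each $(x,\omega)$, the remaining heights have measure at most $4\varepsilon$. On this exceptional event,
$$d(Z_1,TZ_0)\le C\big(D(x)+D(Tx)\big)+D(Z_0).$$
The projected law of $Z_0$, restricted to this event, is at most $4\varepsilon\mu+\theta\mu\le5\varepsilon\mu$. Hence $\|d(Z_1,TZ_0)\|_s\le C\varepsilon^{1/s}\|D\|_s$. Choose $\varepsilon$ small, depending only on $M$ and $p$. ∎

**Proof of Theorem 1.** Let $T\in\Gamma_b$, $T\ne1$, and take $Z$ from Lemma 12. By Lemma 9 and Proposition 10,
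$$|T|_p=\delta(Z_0,TZ_0)\le C\|D_T\|_p+\delta(Z_1,TZ_0).$$
Approximate the pair $(Z_1,TZ_0)$ by a pair $(X,T'X)$, using Lemma 9. We obtain $T'\in\Gamma_b$ with
$$\|D_{T'}\|_s\le\tfrac12\|D_T\|_s\quad(s=p,q),\qquad |T|_p\le(C+1)\|D_T\|_p+|T'|_p .$$
Iterate, stopping if the identity is reached. The displacements of the remainders tend to zero in $L^q$, so their norms $|\cdot|_p$ tend to zero by (5). Summing the geometric series gives
$$|T|_p\le2(C+1)\|D_T\|_p.$$
On $\widehat G$, the left side is the original infimum over smooth isotopies. ∎

**Proof of Corollary 2.** If $\pi_1M$ is finite, then $D_F\le\operatorname{diam}\widetilde M<\infty$ for all $F$. If it is trivial, then $\|D_{gf^{-1}}\|_p=\|d_M(f,g)\|_p$. So Theorem 1 gives both "if" statements.

For the converses, fix two distinct cells of some $\Omega_r$, with lifts $\widetilde Q,\widetilde Q'$. Given a deck transformation $a\ne1$, choose $T\in W_r$ covering the identity, equal to the identity on $\widetilde Q$ and to $a$ on $\widetilde Q'$.

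For any deck transformation $c$, and $x\in\widetilde Q$, $y\in\widetilde Q'$, consider the sum $d(x,cx)+d(y,cay)$. It is bounded below by a positive constant, since $c$ and $ca$ are not both trivial. It is also at least $d(y,ay)-2d(x,y)$. Therefore
$$m(a)=\inf_{c\text{ central}}\|D_{cT}\|_p$$
is positive, and is unbounded in $a$ if $\pi_1M$ is infinite.

Choose $F_i\in\widehat G$ converging to $T$ in $L^q$, covering $f_i\in G$. Then $\|d_M(\mathrm{id},f_i)\|_p\to0$. Every element of $\widehat G$ covering $f_i$ has the form $cF_i$ with $c$ central. The lower bound in Theorem 1 thus gives
$$\liminf_i d_p(\mathrm{id},f_i)\ge m(a).$$
This proves both converses. ∎

**Remark.** Theorem 1 also holds if isotopies may move the boundary along itself. The approximation in Lemma 3 applies to all divergence-free fields tangent to $\partial M$, so by (1), $\widehat G$ is dense in that larger group.
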